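\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{Cor}[prop]{Corollary}
\newtheorem*{gthm}{Guth's theorem}
\newtheorem*{nhc}{Null-homotopy conjecture}
\newtheorem*{mthm}{Main Theorem}
\DeclareMathOperator{\Dil}{Dil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Contraction of areas and the Adams filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a homotopy class of maps $S^m\to S^n$ with Adams filtration $s$ at the prime $p$
cannot be realized with arbitrarily small $k$-dilation when $k<n/p^s$. We construct maps showing
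that the constant $p^s$ is sharp when $s=1$ and when $p^s=4$. In particular, for the non-trivial class in
$\pi_m(S^{m-2})$ the transition occurs at $k=m/4+O(1)$. This disproves Guth's null-homotopy
conjecture and his Uryson width conjecture.
\end{abstract}

\maketitle

\section{Introduction}

The $k$-dilation $\Dil_k(F)$ of a $C^1$ map is the largest factor by which it can increase the volume of
a $k$-dimensional surface. We call a class in $\pi_m(S^n)$ \emph{$k$-thin} if it contains maps between the
unit spheres with arbitrarily small $k$-dilation. A $k$-thin class is also $(k+1)$-thin, so every class has a
threshold. Guth \cite{G} asked where this threshold lies, and found it for the first stem.

\begin{gthm}
For $m\ge4$, the non-zero class in $\pi_m(S^{m-1})$ is $k$-thin if and only if $k>(m+1)/2$.
\end{gthm}

He proved more generally that every class with $m>n$ is $k$-thin for $k>(m+1)/2$, and that this is sharp
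for classes detected by a Steenrod square. Such classes occur only when $m-n$ is $1$, $3$ or $7$. For the
other torsion classes, the only lower bound we know of says that no non-zero class is $2$-thin
(\cite{Gr}, \cite{TW}). The extension to other stems and to odd primes is raised as an open problem in \cite{C}.
For $\pi_m(S^{m-2})$, the best known construction was the suspension method of \cite{G}, which needs $k>m/2$.
Guth proposed the following general bound.

\begin{nhc}
If $d=m-n\ge 1$ and $k\le m/(d+1)$, then no non-zero class in $\pi_m(S^n)$ is $k$-thin.
\end{nhc}

We estimate the threshold for every stable class. For $\alpha\in\pi_d^S$ and $m\ge 2d+2$, let
$k(\alpha,m)$ be the least $k$ for which the corresponding class in $\pi_m(S^{m-d})$ is $k$-thin. The $k$-thin
classes form a subgroup, so it is enough to treat classes of prime power order.

\begin{mthm}
Let $d\ge1$, and let $\alpha\in\pi^S_d$ be a non-zero class of $p$-power order and Adams filtration $s$. Then for all
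$m\ge 2d+2$,
$$\frac{m-d}{p^s}\ \le\ k(\alpha,m)\ \le\ \frac mw+C(\alpha),$$
where we may take any of the following values of $w$:
\begin{enumerate}
\item[(a)] $w=\lceil s/2\rceil+1$;
\item[(b)] $w=p$;
\item[(c)] $w=4$, if $p=2$ and $s\ge2$;
\item[(d)] $w=8$, if $\alpha=\sigma^3\in\pi_{21}^S$.
\end{enumerate}
In particular, $k(\alpha,m)=m/p^s+O(1)$ if $s=1$, if $p^s=4$, or if $\alpha=\sigma^3$.
\end{mthm}

Thus the threshold is a small fraction of $m$ exactly when $p^s$ is large. For the class
$\alpha_1\in\pi^S_{2p-3}$ it is $m/p+O(1)$, which extends Guth's theorem to all primes. We single out two other consequences.

\begin{Cor}\label{allstems}
If $d=m-n\ge1$ and $k<n/2^d$, then every non-contractible map $F:S^m\to S^n$ has $\Dil_k(F)\ge c(m)>0$.
\end{Cor}

\begin{Cor}
The threshold for the non-zero class in $\pi_m(S^{m-2})$ is $m/4+O(1)$. Hence the null-homotopy conjecture is
false for $d=2$ and all large $m$.
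\end{Cor}

The Uryson width conjecture of \cite{G} says that a metric on $S^m$ with $\Lambda^kg\le\Lambda^kg_0$, where $g_0$ is
round and $k\le m/c$, has bounded Uryson $(m-c)$-width. Guth showed that it implies the null-homotopy conjecture
for $d=c-1$. So it is false for $c=3$.

We do not know whether $k(\alpha,m)=m/p^s+O(1)$ for every class. We have not optimized the additive
constants, and for classes detected by a Steenrod square the result of \cite{G} is more precise than ours.

\subsection{On the proof of the lower bound}
Guth reads a Steenrod square off the map $F\times F$. We use all the homotopy invariants that are linear in the
$r$-fold product of $F$. Invariants of this kind were studied by Podkorytov \cite{P}, who identified them
in the stable range with the Curtis filtration. For $r=p^s$ they detect Adams filtration $s$.

We compute these invariants by counting intersections with products of random polyhedra in the target. If each
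factor has codimension at least $k$ and $\Dil_k(F)$ is small, there are usually no intersections. The polyhedra are
built by repeated coning, and we average over the vertices as Federer and Fleming do. The cones of codimension
exactly $k$ have to share a vertex $y$. This puts a density $|x-y|^{-k}$ in each factor, and the product of $r$ such
densities is integrable when $rk<n$.

\subsection{On the construction of maps with small $k$-dilation}
Suppose that a map on a $j$-cell can be rewritten as a sum of far fewer than $\ell^j$ copies of itself, each scaled
by $1/\ell$ in the target. Then each copy can be given a ball of radius much larger than $1/\ell$, and the dilation drops.
This count underlies Guth's h-principle, and Wenger and Young \cite{WY} iterate it to make maps of low rank.
Self-maps that are efficient on each cell are also used in \cite{BM}.

We run the iteration on a complex whose cells are labelled by tuples of simplices in the target. A simplex of dimension
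less than $k$ never has to be subdivided, and in dimensions below about $wk$ every tuple of length at least $w$ contains one.
Goodwillie calculus lets us control the shorter tuples. For (c) the count alone is not enough. There we also
use that a Whitehead product is thin when one of its factors is, a phenomenon related to an example of Kumanduri \cite{K}.

\subsection{Outline of the paper}
Section 2 collects background. Sections 3 and 4 prove the lower bound. Section 5 contains the geometric
construction. Section 6 applies it to prove (a), (b) and (d), and Section 7 proves (c). Section 8 lists open problems.

\section{Basic facts}

The $k$-dilation is the supremum of the product of the $k$ largest singular values of $dF$. If $\Dil_k(F)\le1$
and $b\ge k$, then $\Dil_b(F)\le\Dil_k(F)$. See \cite{G} for this and for the fact that the $k$-thin classes form a subgroup.

A spectrum is \emph{$e$-connective} if it has no homotopy below degree $e$. A stable map has Adams filtration at least $s$
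at $p$ if it is a composite of $s$ maps that vanish on mod $p$ homology. Let $I$ be the fiber of $\Sp\to H\Z$. It is standard
that in positive stems the $H\Z$-based and the mod $p$ Adams filtrations agree. That is, a $p$-primary class of filtration at least
$s$ lifts to $I^{\wedge s}$. Since $I_{(p)}$ is $(2p-3)$-connective, a non-zero class in $\pi_d^S$ has
$s\le d/(2p-3)$, and so $p^s\le 2^d$. The hypothesis of Corollary \ref{allstems} forces $m\ge 2d+2$, so that corollary
follows from the lower bound.

We use the following facts from Goodwillie calculus \cite{Go}. A reduced homotopy functor $A$ on pointed spaces has universal
$t$-excisive approximations $P_tA$, and $P_t$ commutes with homotopy pullbacks. There are natural fibration sequences
\begin{equation}\label{tower}
P_tA\to P_{t-1}A\to\Omega^\infty\Sigma D_tA,\qquad D_tA(K)=(\partial_tA\wedge K^{\wedge t})_{h\Sigma_t}.
\end{equation}
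The functor $P_t\Sigma^\infty A$ depends only on $P_tA$ \cite{AC}. For the identity functor, $P_1=Q=\Omega^\infty\Sigma^\infty$,
the spectrum $\partial_t(\id)$ is a finite wedge of spheres of dimension $1-t$, and $\partial_2(\id)=\Sp^{-1}$ with the trivial action \cite{J}.
By the Yoneda lemma, if $E$ is a reduced functor to spectra, then homotopy classes of natural maps
$\Sigma^eK\to\Omega^\infty E(K)$ correspond to $\pi_eE(S^0)$. Those from $\Sigma^eK^{\wedge u}$ form a summand of $\pi_eE(\bigvee_uS^0)$.

\section{Mappings detected by invariants of finite order}

Let $\mathcal O_r$ be the category of the sets $\{1,\dots,t\}$, $1\le t\le r$, and surjections. A pointed space $X$
gives a contravariant functor $t\mapsto X^{\wedge t}$, on which surjections act by diagonal maps. Fix an ordered smooth
triangulation of $S^m$, and give $(S^m)^t$ the product triangulation. The reduced simplicial chains of
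$(S^m)^{\wedge\bullet}$ form a finite free complex over $\mathcal O_r$. As generators we take one simplex from each
$\Sigma_t$-orbit of simplices in $(S^m)^t$ whose coordinates are distinct and differ from the base point. We call these
the \emph{basic simplices}. Using singular chains in the target, put
$$\mathcal W_r(X)=\Hom_{\mathcal O_r}\big(\tilde C_*((S^m)^{\wedge\bullet}),\ \tilde C_*(X^{\wedge\bullet})\big).$$
The powers of a pointed map $F:S^m\to X$ form a $0$-cycle. Its class $[F]_r\in H_0\mathcal W_r(X)$ is a homotopy invariant of $F$.
Arone's theorem (\cite{Ar}, see also \cite{AK}) says that this construction is the $r$-excisive approximation of the functor
$X\mapsto\tilde C_*\Map_*(S^m,X)$.

The next proposition is close to Podkorytov's theorem. We prove it directly, by an argument in the spirit of the Kahn--Priddy theorem \cite{KP}.

\begin{prop}\label{detect}
Let $m>n$ and $r=p^s$. If $F:S^m\to S^n$ has $[F]_r=0$, then its stable class has Adams filtration at least $s+1$ at $p$.
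\end{prop}

\begin{proof}
For a spectrum $Y$, the Tate diagonal \cite[III.1]{NS} and the boundary map give a natural map
$$\delta:Y\to(Y^{\wedge p})^{tC_p}\to\Sigma(Y^{\wedge p})_{hC_p}.$$
We claim that $\delta$ is injective on $H_{-j}(\,\cdot\,;\F_p)$ for $j\ge1$. Write $H=H\F_p$, and first take $Y=\Sp^{-j}$.
The functor $Y\mapsto(H\wedge Y^{\wedge p})^{tC_p}$ is exact, so the map from $\Sp^{-j}$ to its value is a desuspension of the
unit $\Sp\to H^{tC_p}$, which is non-zero. It stays non-zero under the boundary map, because
$(H\wedge Y^{\wedge p})^{hC_p}$ has no homotopy above degree $-jp$. Next, $H\wedge\Sp^{-j}\to H\wedge\Sigma^{-j}H$ splits as a map of
$H$-modules, so $\delta$ is non-zero on the bottom class of $\Sigma^{-j}H$. Any non-zero class in $H_{-j}(Y;\F_p)$ is sent to that
bottom class by some map $Y\to\Sigma^{-j}H$. The claim follows by naturality.

Let $U(Y)$ be the $m$-fold suspension of the fiber of $\delta$ on $\Sigma^{-m}Y$. By the claim, $U(Y)\to Y$ vanishes on mod $p$
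homology in degrees below $m$. For $Y=\Sp^0$ the target of $\delta$ is $1$-connective, so $U(\Sp^m)\to\Sp^m$ has a section.
Iterating, we get a section $\iota:\Sp^m\to U^s(\Sp^m)$. Then $F\mapsto U^s(\Sigma^\infty F)\circ\iota$ is a natural pointed map
$$\Map_*(S^m,X)\to\Omega^{\infty+m}U^s(\Sigma^\infty X).$$
The functor $X\mapsto U^s(\Sigma^\infty X)$ is $p^s$-excisive. By Arone's theorem, the integral Hurewicz image of
$U^s(\Sigma^\infty F)\circ\iota$ is therefore a linear function of $[F]_r$, and in our case it vanishes.

The spectra $U^i(\Sp^n)$ are bounded below and of finite type. Localize them at $p$ and give them minimal cell structures.
Let $Y_i$ be the $(m-1)$-skeleton of $U^i(\Sp^n)$. Its mod $p$ homology injects into that of $U^i(\Sp^n)$. Since the Hurewicz
image vanishes, our lift compresses into $Y_s$. So the stable class of $F$ factors as
$$\Sp^m\to Y_s\to Y_{s-1}\to\dots\to Y_0=\Sp^n_{(p)},$$
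and each of these $s+1$ maps vanishes on mod $p$ homology.
\end{proof}

\section{Proof of the lower bound}

The lower bound in the Main Theorem follows from Proposition \ref{detect} and the next result.

\begin{prop}\label{lower}
Suppose that $r\ge2$ and $rk<n$. If $F_0:S^m\to S^n$ has $[F_0]_r\ne0$, then the class of $F_0$ is not $k$-thin.
\end{prop}

Write $S^n=\R^n\cup\infty$, with base point $\infty$. Let $y,v_1,v_2,\dots$ be independent random points, uniform in the unit ball
$B\subset\R^n$. Each random object below is a function of $y$ and finitely many of the $v_i$. We call such objects \emph{independent}
if they use disjoint sets of the $v_i$, and we call $v_i$ \emph{fresh} if it has not been used. Implied constants never depend on $F$.

\subsection{Diffuse sets}
Let $1\le u\le r$. A random compact polyhedron $K\subset B$ is \emph{$(b,u)$-diffuse} if
$$\Prob\big(K\cap B(x,\rho)\neq\emptyset\ \big|\ y\big)\lesssim\rho^b\,(|x-y|+\rho)^{-uk}$$
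for all $x$ and all $0<\rho\lesssim 1$. We write $v*K$ for the cone over $K$ with vertex $v$.

\begin{lemma}\label{diffuse}
Suppose that $K$ is $(b,u)$-diffuse.
\begin{enumerate}
\item Almost surely $\dim K\le n-b$. In particular $K$ is empty if $b>n$.
\item If $K'$ is $(b',u')$-diffuse and independent of $K$, and $u+u'\le r$, then $K\cap K'$ is $(b+b',u+u')$-diffuse.
\item If $2\le b\le n$ and $v$ is fresh, then $v*K$ is $(b-1,u)$-diffuse.
\item If $b=k+1$, then $y*K$ is $(k,u)$-diffuse.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta=uk<n$. The expected number of cubes of a $\rho$-grid that meet $K$ is $\lesssim\rho^{b-n}$, and this gives (1).
For (2), the conditional probabilities multiply.

For (3), write $v=x-a\theta$ with $|\theta|=1$. The event $a\le2\rho$ has probability $\lesssim\rho^n$. Otherwise, if $v*K$ meets
$B(x,\rho)$, then $K$ comes within $\rho'\sim\rho/a$ of a segment of length $3$ leaving $x$ in the direction $\theta$. Cover this segment by
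balls of radius $\rho'$. Given $v$ and $y$, the probability is
$$\lesssim(\rho/a)^{b-1}\int_0^3(|x+\tau\theta-y|+\rho)^{-\beta}\,d\tau.$$
Average over $v$ with the measure $a^{n-1}da\,d\theta$. The integral in $a$ converges, and we get
$$\rho^{b-1}\int_{|z-x|\le3}|z-x|^{1-n}(|z-y|+\rho)^{-\beta}\,dz\lesssim\rho^{b-1}(|x-y|+\rho)^{-\beta},$$
because $\beta<n$.

For (4), put $a=|x-y|$. If $a\le2\rho$ there is nothing to prove, since $\beta\ge k$. Otherwise $K$ must meet the shadow of $B(x,\rho)$
as seen from $y$. At distance $\tau$ from $y$, this shadow has width $\sim\rho\tau/a$. Covering it by balls of these radii, we bound the probability by
$$\int_{a/2}^3(\rho\tau/a)^k\tau^{-\beta}\,d\tau\lesssim\rho^ka^{-\beta}.\qedhere$$
\end{proof}

\subsection{Tame chains}
The group $H_0\mathcal W_r(S^n)$ is finitely generated. So we can choose $R=\Z/N$ such that $[F_0]_r$ is still non-zero with coefficients
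in $R$. We use these coefficients for the rest of this section.

For a PL chain $c$ of codimension $b\geq k$ in $\R^n$, define
$$h_v(c)=\begin{cases}v*c&\text{if } b\ge k+2,\\ y*(c-v*\partial c)&\text{if } b=k+1,\\ 0&\text{if } b=k.\end{cases}$$
Put $\epsilon_v(c)=\deg(c)\,v$ for $0$-chains, and $\epsilon_v(c)=0$ otherwise. Note that $n\ge k+2$. A direct check gives
\begin{equation}\label{contract}
\partial h_v(c)+h_v(\partial c)=c-\epsilon_v(c),
\end{equation}
provided that $b>k$, or that $b=k$ and $c=y*\partial c$.

We now define a countable family of random chains, called \emph{tame}. Each has a codimension $b$ and a multiplicity $u\le r$.
The points $v_i$ are tame, with $b=n$ and $u=1$. If $c$ is tame and $v$ is fresh, then $\partial c$ and $h_v(c)$ are tame, with the same
multiplicity. If $c$ and $c'$ are independent tame chains with $u+u'\le r$, then their intersection chain is tame, with multiplicity $u+u'$.
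By Lemma \ref{diffuse} and induction, the supports of $c$ and $\partial c$ are $(b,u)$-diffuse and $(b+1,u)$-diffuse. The same lemma gives, almost
surely, the general position needed to define the intersections (see \cite{M}). Every non-zero tame chain has codimension at least $k$, and those of
codimension $k$ satisfy $c=y*\partial c$. So \eqref{contract} holds for all tame chains.

Fix values of the random points. Let $\mathcal T_t$ be the $R$-span of the products $c_1\times\dots\times c_t$ of independent tame chains
with total multiplicity at most $r$. These complexes are closed under permutations and under intersection with diagonals.

\begin{lemma}\label{acyclic}
The homology of $\mathcal T_t$ is $R$, generated by a point.
\end{lemma}

\begin{proof}
Given a cycle, choose $t$ distinct points that are fresh for all its terms, and let $h_i,\epsilon_i$ be the corresponding operators. The operator
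$\sum_i\epsilon_1\otimes\dots\otimes\epsilon_{i-1}\otimes h_i\otimes1\otimes\dots\otimes1$ takes each term into $\mathcal T_t$.
By \eqref{contract}, it gives a homology from the cycle to a multiple of a point.
\end{proof}

A \emph{tame set} is a product $K_1\times\dots\times K_t$, where each $K_i$ is an intersection of supports of tame chains, and all these
chains are independent with total multiplicity at most $r$. Its codimension is the sum of their codimensions.

\begin{lemma}\label{miss}
Let $\tau$ be a $j$-simplex of $(S^m)^t$, let $K$ be a tame set of codimension $b\ge j$, and suppose $\Dil_k(F)\le1$. The probability that
$F^{\times t}(\tau)$ meets $K$ is $\lesssim\Dil_k(F)$. If $b>j$, it is zero.
\end{lemma}

\begin{proof}
Each $K_i$ is $(b_i,u_i)$-diffuse, and we may assume $k\le b_i\le n$. Since $\sum u_ik<n$, H\"older's inequality shows that
$\prod_i|x_i-y|^{-u_ik}$ has bounded average over $y$, uniformly in the $x_i$. So for any balls,
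\begin{equation}\label{joint}
\Prob\big(K_i\cap B(x_i,\rho_i)\ne\emptyset\text{ for all }i\big)\lesssim\prod_i\rho_i^{b_i}.
\end{equation}
Fix $\gamma>0$, and let $\delta$ be small in terms of $\gamma$ and $F$. Cover $\tau$ by $\lesssim\delta^{-j}$ products of $\delta$-balls.
If $s_1\ge s_2\ge\cdots$ are the singular values of $dF$ at the center of the $i$-th ball, then the part of its image in $B$ lies in a box with sides
$\lesssim(s_l+\gamma)\delta$. We can cover this box by
$$\lesssim(\delta/\rho_i)^{b_i}\prod_{l\le b_i}(s_l+\gamma)$$
balls of radius $\rho_i=(s_{b_i}+\gamma)\delta$. By \eqref{joint}, the total probability is
$\lesssim\delta^{b-j}\prod_i\sup\prod_{l\le b_i}(s_l+\gamma)$. Let $\delta\to0$ and then $\gamma\to0$, and use $\Dil_{b_i}(F)\le\Dil_k(F)\le 1$.
\end{proof}

\subsection{Proof of Proposition \ref{lower}}
Fix values of the random points for which all tame sets have at most the expected dimension. Call a singular simplex of
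$(S^n)^{\wedge t}=\R^{nt}\cup\infty$ \emph{generic} if each of its $j$-faces misses every tame set of codimension greater than $j$. There are
countably many tame sets, so by general position the generic simplices compute the homology. The preimage of a tame set under a diagonal map is a tame set
of the same codimension, so diagonal maps preserve generic simplices. Hence we may use generic chains to compute $H_*\mathcal W_r(S^n)$.

Intersection numbers give a chain map from the generic chains on $(S^n)^{\wedge t}$ to $\Hom(\mathcal T_t,R)$, natural over $\mathcal O_r$.
The ring $R$ is self-injective, so Lemma \ref{acyclic} shows that this map is a quasi-isomorphism. Filtering by the basic simplices, we see that
$\mathcal W_r(S^n)\otimes R$ is quasi-isomorphic to the dual of a complex whose elements are families $(D_\tau)$, with one chain $D_\tau\in\mathcal T_{t(\tau)}$
for each basic simplex $\tau\subset (S^m)^{t(\tau)}$. Since $[F_0]_r\ne0$, there is such a family, with $D_\tau$ of codimension $\dim\tau$, such that
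$$\sum_\tau F^{\times t(\tau)}(\tau)\cdot D_\tau\ne0$$
for every $F$ homotopic to $F_0$ whose powers are generic on all simplices. In particular, there is a finite list of pairs $(\tau,K)$, where $K$ is a tame set
of codimension $\dim\tau$, such that for every such $F$, one of the sets $F^{\times t(\tau)}(\tau)\cap K$ is non-empty.

There are countably many possible lists. So one list has this property for a set of values of the random points of outer measure $c_0>0$.
Now let $F$ be homotopic to $F_0$, with $\Dil_k(F)\le1$. After a rotation, $F$ is pointed. By Lemma \ref{miss}, its powers are almost surely generic, and the
probability that one of the listed intersections is non-empty is $\lesssim\Dil_k(F)$. Therefore $\Dil_k(F)\gtrsim c_0$. \qed

\section{Mappings with small $k$-dilation, the subdivision method}

From now on $\mu$ is an integer that is large in terms of $\alpha$, and $k>\mu+1$.

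\subsection{Natural complexes}
Let $\mathcal D$ be the category of finite pointed CW complexes, whose cells are Euclidean simplices attached by PL maps, and pointed PL maps.
Here a continuous map is PL if each open cell of its domain is a finite union of relatively open polytopes, each mapped affinely into an open cell.
Its $k$-dilation is the largest $k$-dilation of an affine piece.

A \emph{natural complex} is a functor $Z$ on $\mathcal D$, built from a point by attaching cells $\Delta^j\times\Hom(X_\gamma,-)$ along PL maps.
It is \emph{finite} if there are finitely many indices $\gamma$. A natural map $f:Z\to\id$ is determined by the maps $f_\gamma:\Delta^j\to X_\gamma$,
and we define its dilation to be the largest $k$-dilation of an $f_\gamma$ on the open cell. Every functor from $\mathcal D$ to pointed spaces is weakly
equivalent to a natural complex. Obstruction theory and the Hurewicz theorem apply cell by cell, working in the spaces $Z(X_\gamma)$. All maps and homotopies
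below are natural.

For any functor $Z$, we say that $Z\to\id$ is \emph{thin through dimension $m$} if, for every finite natural complex $Z'$ of dimension at most $m$ and
every map $Z'\to Z$, the composite $Z'\to\id$ is homotopic to PL maps of arbitrarily small dilation.

\begin{lemma}\label{smooth}
Suppose that $Z\to\id$ is thin through dimension $m$, and let $X=\Delta^n/\partial\Delta^n$. Then every class in the image of
$\pi_mZ(X)\to\pi_m(S^n)$ is $k$-thin.
\end{lemma}

\begin{proof}
Let $Z'$ have a single cell $\Delta^m\times\Hom(X,-)$, attached to the point. We get PL representatives $(\R^m,\infty)\to X$ with small dilation, constant
outside $\Delta^m$. Compose with a fixed smooth collapse $X\to S^n$ that is constant near $\partial\Delta^n$. The result is smooth on each simplex of a linear
triangulation. For $j=0,\dots,m-1$ in turn, precompose with a smooth map that retracts a thin tube around each $j$-face onto that face, cut off inside the
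region where the map is already smooth. If the tubes are thin enough, these maps are $3$-Lipschitz. The result is smooth, and its dilation has grown by a bounded factor.
\end{proof}

\subsection{Slack}
A functor from $\mathcal D$ to non-negatively graded chain complexes has \emph{finite type} if each chain group is a summand of a finite sum of functors
$\Z\Hom(X,-)$. A natural map between such chain groups is a matrix of sums of signed morphisms of $\mathcal D$, which we call its \emph{terms}.

Such a complex has \emph{slack $e$ through degree $m$} if the following holds for each $e'<e$. For all $\ell\ge1$ there is a chain map
$\Phi_\ell=1-\partial T_\ell-T_\ell\partial$ which, in each degree $j\le m$, has $O(\ell^{j-e'})$ terms, each of $k$-dilation $O(\ell^{-k})$.
Composing with fixed matrices only changes the constants. So the property is invariant under chain homotopy equivalence, and even under maps that are
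$(m+1)$-connected. We use the same words for any complex that is quasi-isomorphic in this range to one of finite type. Slack adds under tensor products, since
$\Z\Hom(X,-)\otimes\Z\Hom(X',-)=\Z\Hom(X\vee X',-)$.

\begin{lemma}\label{ext}
An extension of two complexes with slack $e$ has slack $e$.
\end{lemma}

\begin{proof}
Write the extension as a direct sum with a triangular differential. Fix a large $\ell_0$, and let $T$ be the direct sum of the two operators $T_{\ell_0}$.
Then $\Phi=1-\partial T-T\partial$ is triangular. In degree $j$, its diagonal blocks have at most $A\ell_0^{j-e'}$ terms, of dilation at most $A\ell_0^{-k}$,
where $A$ does not depend on $\ell_0$. Each product in the expansion of $\Phi^i$ contains at most one off-diagonal factor. So $\Phi^i$ has
$O(i(A\ell_0^{j-e'})^i)$ terms, of dilation $O((A\ell_0^{-k})^i)$. Use $\Phi^i$ for $\ell\sim(A^{-1/k}\ell_0)^i$. The loss in the exponent $e'$ tends to zero as $\ell_0\to\infty$.
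\end{proof}

Let $\Sing(X)$ be the complex of PL simplices in $X$ that send their $\mu$-skeleton to the base point. It is $\mu$-connected, and it is equivalent to $X$
when $X$ is $\mu$-connected. Let $\mathcal C$ be its reduced chain complex. Then $\mathcal C_a$ vanishes for $a\le\mu$, and it is a summand of
$\Z\Hom(\bar\Delta^a,-)$, where $\bar\Delta^a$ is $\Delta^a$ with its $\mu$-skeleton collapsed. We write $[e]$ for a shift up by $e$.

\begin{lemma}\label{count}
Let $c\ge 0$, $w\ge2$, $\mu\ge cw$ and $e\ge-ct$. Through degree $w(k-c)-1$, the complex $\mathcal C^{\otimes t}[e]$ has slack
$\max(e,-c(w-1))$. If $t\ge w$, it also has slack $1$.
\end{lemma}

\begin{proof}
Edgewise subdivision cuts $\Delta^a$ into $\ell^a$ simplices of size $O(1/\ell)$, compatibly with faces. Coning gives a chain homotopy $T$ to the identity
with $O(\ell^a)$ affine terms in degree $a$. We must deform these affine simplices so that they lie in $\Sing(\bar\Delta^a)$. For each affine simplex of dimension at
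most $\mu$, choose a PL null-homotopy in the image of the smallest face containing it. We can do this compatibly with faces, since each $\bar\Delta^a$ is
$\mu$-connected. Extend to the higher simplices by fixed PL retractions, taking the constant homotopy on the faces of $\Delta^a$ itself. The null-homotopies have
dimension at most $\mu+1<k$, so this deformation increases $k$-dilation by a bounded factor.

Now replace $T$ by zero in degrees below $k$, and put $\Phi_\ell=1-\partial T-T\partial$. In a degree $a<k$, the map $\Phi_\ell$ is the identity, which has $k$-dilation zero
on $\bar\Delta^a$. In a degree $a\ge k$, it has $O(\ell^a)$ terms of dilation $O(\ell^{-k})$. (In degree $k$ there are extra terms $T\partial$. They lie in $(k-1)$-faces and
have dilation zero.)

Consider the summand $\mathcal C_{a_1}\otimes\dots\otimes\mathcal C_{a_t}[e]$, of degree $j=e+\sum a_i$. On it, $\Phi_\ell^{\otimes t}$ has $O(\ell^{j-e_*})$ terms, where
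$e_*=e+\sum_{a_i<k}a_i\ge e$. Let $u$ be the number of indices with $a_i\ge k$. Then $j\ge\sum(a_i-c)\ge u(k-c)$, so $u\le w-1$. Finally,
$$e_*\ge-cu+\sum_{a_i<k}(a_i-c)\ge-c(w-1)+(t-u)(\mu+1-c).\qedhere$$
\end{proof}

\subsection{The iteration}

\begin{prop}\label{iterate}
Let $Z_0\to Z\xrightarrow{f}\id$ be maps of functors on $\mathcal D$, where $Z_0$ and $Z$ take $2$-connected values. Suppose that $Z_0\to\id$ is thin through
dimension $m$, and that $C_*(Z,Z_0)$ has positive slack through degree $m$. Then $f$ is thin through dimension $m$.
\end{prop}

\begin{proof}
We may assume that $Z_0$ is a natural complex. The lowest homology of a complex of finite type is finitely generated. So by the Hurewicz theorem, we may replace $Z$ by
an $(m+1)$-connected approximation, obtained from $Z_0$ by attaching finitely many cells of dimensions $3,\dots,m+1$. Write $Z^j$ for the relative skeleta. Fix $e'>0$ as in
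the definition of slack, and a large $\ell$.

First we realize $\Phi_\ell$ by a cellular map $\Psi:Z^m\to Z^m$, homotopic to the inclusion in $Z$ relative to $Z_0$. Suppose that the homotopy is defined on $Z^{j-1}$.
Since $\pi_{j+1}(Z^{j+1},Z^j)=C_{j+1}$, we can extend it over a $j$-cell $\gamma$ so that its track represents $T_\ell\gamma$. The far end then represents $\Phi_\ell\gamma$.
Since $\pi_j(Z^j,Z^{j-1})=C_j$, we can put this end in the following form, without changing it on the boundary. For each term $\pm\lambda\gamma'$ of $\Phi_\ell\gamma$,
a small simplex is mapped affinely onto the cell $\lambda\gamma'$. These small simplices are disjoint, and the rest of $\gamma$ is mapped to $Z^{j-1}$ by some PL map.
There are $O(\ell^{j-e'})$ terms, so the small simplices can be taken to be homothetic or reflected copies of $\Delta^j$ of size $\gtrsim\ell^{-1+e'/j}$.

Let $f':Z\to\id$ be any PL map. On a small simplex, $f'\Psi$ is $\lambda\circ f'_{\gamma'}$ composed with an affine map. So its dilation there is at most the dilation of
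$f'_{\gamma'}$ times
$$O(\ell^{-k})\cdot O(\ell^{k-ke'/j}).$$
We fix $\ell$ so that this factor is at most $1/2$.

Only finitely many cells of $Z_0$, all of dimension at most $m$, are involved in the attaching maps of $Z^m$, in $\Psi$, and in a given map $Z'\to Z^m$. Homotope $f$ to have
dilation at most $\varepsilon$ on these cells. Let $D_j(i)$ be the largest dilation of $f\Psi^i$ on a relative $j$-cell. Since $\Psi$ is the identity on $Z_0$,
$$D_j(i+1)\le\max\Big(\tfrac12D_j(i),\ C\varepsilon,\ C\max_{j'<j}D_{j'}(i)\Big),$$
where $C\ge1$ depends only on $\Psi$. By induction on $j$, we get $\limsup_iD_j(i)\le C^j\varepsilon$. The maps $f\Psi^i$ are homotopic to $f$, and $\varepsilon$ is arbitrary.
\end{proof}

\section{Upper bounds for all classes}

We regard a homotopy functor $A$ as a functor on $\mathcal D$ by composing it with $\Sing$. In what follows, $C$ denotes constants that do not depend on $k$, $m$ or $n$.

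\subsection{Admissible functors}
A reduced homotopy functor $A$ is \emph{admissible, with bounds $e_t$,} if $e_t\ge-ct$ for some $c$, and the following holds for sufficiently connected $K$.
The space $A(K)$ is simply connected, and in any finite range of degrees, $\tilde C_*A(K)$ is naturally a finite iterated extension of complexes
$\tilde C_*(K)^{\otimes t}[e]$ with $t\ge1$ and $e\ge e_t$.

\begin{lemma}\label{adm}
\begin{enumerate}
\item The functors $\id$ and $\Omega^\infty(\partial\wedge K^{\wedge t})_{h\Sigma_t}$, for $\partial$ bounded below and of finite type, are admissible. Admissible functors are closed under
smash products, cofibers, homotopy orbits of finite groups, homotopy pullbacks and composition.
\item If $A$ is admissible and $\partial_tA$ is $c_t$-connective for $t\le t_0$, then for $t\le t_0$ we may take $e_t$ to be the minimum of $c_{t_1}+\dots+c_{t_u}$ over
all partitions $t=t_1+\dots+t_u$.
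\item If $A$ is admissible, then $A(S^n)\to P_1A(S^n)$ is $(2n-C)$-connected.
\end{enumerate}
\end{lemma}

\begin{proof}
For a connected spectrum $E$, the chains on $\Omega^\infty E$ have a convergent tower with layers $(C_*E)^{\otimes u}_{h\Sigma_u}$ \cite{AK}. By Eilenberg--Moore, the chains on a
pullback $A\times_BA'$ have a convergent tower with layers $C_*A\otimes(\tilde C_*B[-1])^{\otimes u}\otimes C_*A'$. Homotopy orbits are filtered by the cells of a classifying space.
These facts give (1).

For (2), admissibility shows that the Taylor tower of $\tilde C_*A$ converges, and that its derivatives have finite type. If the $t$-th derivative is $e_t$-connective, then the
$t$-th layer is an extension of complexes $\tilde C_*(K)^{\otimes t}[e]$ with $e\ge e_t$. This derivative depends only on $P_tA$. Applying the two towers above to the fibrations \eqref{tower},
we see that it is built from shifts of the homology of $\partial_{t_1}A\wedge\dots\wedge\partial_{t_u}A$ by non-negative amounts.

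For (3), the map is an equivalence on the linear parts of the chain functors, and the other layers are $(2n-C)$-connective.
\end{proof}

Lemmas \ref{ext} and \ref{count} give the following criterion.

\begin{lemma}\label{crit}
Suppose that $A$ is admissible, with $e_t\ge1$ for all $t<w$. If $\mu$ is large, then $\tilde C_*A$ has slack $1$ through degree $wk-C$.
\end{lemma}

Suppose that such an $A$ has a map to $\id$, and that $\alpha$ lies in the image of $\pi_d\partial_1A\to\pi_d\Sp$. By Lemma \ref{adm}(3), $\alpha$ lifts to $\pi_mA(S^{m-d})$ for large $m$.
By Proposition \ref{iterate}, with $Z_0$ a point, and Lemma \ref{smooth}, we get $k(\alpha,m)\le m/w+C$. Small values of $m$ are absorbed in the constant. So it remains to find suitable functors.

\subsection{Proof of (a) and (d)}\label{ad}
Let $\mathcal E\to\Sp$ be a map, where $\mathcal E$ is $a$-connective and of finite type, with $a\ge1$. Put
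$$Z_{\mathcal E}(K)=K\times_{QK}\Omega^\infty(\mathcal E\wedge K).$$
Its derivatives are $\mathcal E$ and $\partial_t(\id)$ for $t\ge2$. By Lemma \ref{adm}, it is admissible with $e_1=a$ and $e_t=1-t$ for $t\ge 2$. In particular,
\begin{equation}\label{stage}
Z_I\to\id\ \text{ is thin through dimension }2k-C.
\end{equation}

Now let $A$ be the $s$-fold composite of $Z_{\mathcal E}$ with itself, so that $\partial_1A=\mathcal E^{\wedge s}$. Substituting the description of the chains into itself, we get layers
indexed by trees with $s$ levels and $t$ leaves. A vertex with one child contributes a shift of at least $a$. A vertex with $u\ge2$ children contributes at least $1-u$, and these numbers sum to $1-t$.
A level that has no vertex with one child at least doubles the number of vertices. So we may take
$$e_t=a\,(s-\lfloor\log_2t\rfloor)-(t-1).$$
For $\mathcal E=I$ and $a=1$, this is positive when $t\le\lceil s/2\rceil$. Since $\alpha$ lifts to $I^{\wedge s}$, this proves (a). For $\sigma:\Sp^7\to\Sp$, with $a=7$ and $s=3$, it is positive when
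$t\le7$. This proves (d). The class $\sigma^3$ is detected by $h_3^3$, so its filtration is $3$.

\subsection{Proof of (b)}
Let $I_p$ be the $p$-primary summand of $I$. For $2\le t<p$, let $\partial'_t$ be the $p$-primary summand of the $(2-t)$-connective cover of $\partial_t(\id)$. It is
$(2p-2-t)$-connective, and so $1$-connective. Put $E_t(K)=(\partial'_t\wedge K^{\wedge t})_{h\Sigma_t}$.

We construct $Z_t\to P_t(\id)$ for $t<p$, with layers $I_p\wedge K,E_2,\dots,E_t$. Start with $Z_1=\Omega^\infty(I_p\wedge K)$. Given $Z_{t-1}$, we claim that the composite
$$\Sigma^\infty Z_{t-1}\to\Sigma D_t(\id)\to\Sigma\big(D_t(\id)/E_t\big)$$
is null. The target is $t$-excisive, so we may replace the source by $P_t\Sigma^\infty Z_{t-1}$. As in the proof of Lemma \ref{adm}(2), the derivatives of this functor are $1$-connective and
$p$-torsion. So we may localize the target at $p$, and the source is built from cells $\Sigma^eK^{\wedge u}$ with $e\ge1$. Since $t!$ is invertible, the localized target takes finite sets to spectra whose
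homotopy lies in degree $2-t\le0$. The claim follows from the Yoneda lemma.

Thus the obstruction in \eqref{tower} factors through a map $Z_{t-1}\to\Omega^\infty\Sigma E_t$, and we let $Z_t$ be its fiber. Finally put $A=\id\times_{P_{p-1}(\id)}Z_{p-1}$. This functor is admissible, its
derivatives are $1$-connective for $t<p$, and $\partial_1A=I_p$. Lemmas \ref{adm} and \ref{crit} now give (b).

\section{Classes of filtration two}

In this section $\alpha\in\pi_d^S$ is $2$-primary of filtration at least $2$, so $d\ge2$. We first show that a certain family of Whitehead products is thin. Then we show that $\alpha$ is thin relative to that family.

\subsection{A family of Whitehead products}
Choose a finite spectrum $\mathcal E$, with cells of positive dimension, and a $(d+1)$-connected map $\mathcal E\to I$. For large $q$, the composite $\mathcal E\to\Sp$ desuspends to a map $g:E\to S^q$, where $E$ is a
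finite complex whose cells, apart from the base point, have dimension greater than $q$. Put
$$c=q+1,\qquad\Lambda=\Omega^cK,\qquad M=S^q\wedge\Lambda .$$
Evaluation gives $\Sigma M\to K$. The Whitehead product $M*M\to\Sigma M\vee\Sigma M\to K$ is invariant under the involution of the join. Equivariantly,
$$M*M\simeq S^{\sgn}\wedge M\wedge M\cong S^q\wedge S^{c\,\sgn}\wedge\Lambda\wedge\Lambda,$$
where $\sgn$ is the sign representation of $C_2$. Precomposing with $g$ on the first factor, we get a natural map
$$N(K)=\big(E\wedge S^{c\,\sgn}\wedge\Lambda\wedge\Lambda\big)_{hC_2}\to K.$$
The functor $N$ is admissible, and $\partial_1N=0$. The Whitehead product identifies the fiber of $K_1\vee K_2\to K_1\times K_2$ with $\Omega K_1*\Omega K_2$. Hence
$\partial_2N\to\partial_2(\id)$ is the map $\Sigma^{-1}\mathcal E\to\Sigma^{-1}\Sp$, with trivial actions.

By Eilenberg--Moore, $\Lambda$ is admissible with $e_t=-ct$. So by Lemma \ref{count},
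\begin{equation}\label{loops}
\tilde C_*\Lambda\ \text{ has slack }-c(w-1)\text{ through degree }w(k-c)-1,\qquad w=2,4.
\end{equation}

\begin{lemma}\label{passive}
Let $V$ be a finite natural complex with $\mu$-connected values, and suppose that $\Sigma V\to\id$ is homotopic to maps of arbitrarily small dilation. Then its Whitehead product
$V*M\to\id$ with $\Sigma M\to\id$ is thin through dimension $4k-C$.
\end{lemma}

\begin{proof}
We first treat $V$ as a separate variable. Work on pairs $(X,Y)$ in $\mathcal D\times\mathcal D$, with target $X\vee\Sigma Y$, and measure dilation only over $X$. Section 5 applies without change.
Morphisms of the second variable now have dilation zero. So $\mathcal C(Y)$ has slack $\mu+1$, with $\Phi_\ell=1$. By \eqref{loops}, the chains on $\Sing(Y)*M(\Sing X)$ have positive slack through degree $4k-C$.
By Proposition \ref{iterate}, the Whitehead product
$$\Sing(Y)*M(\Sing X)\to\Sigma Y\vee X$$
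is thin through that dimension.

Now substitute $Y=V(X)$, which is a union of objects of $\mathcal D$. Let $Z'\to V*M$ be a map from a finite natural complex of dimension at most $4k-C$. It factors through a finite model of the
two-variable functor. So for any $\varepsilon>0$, we can homotope $Z'\to\Sigma V(X)\vee X$ to a PL map with dilation at most $\varepsilon$ over $X$. Its dilation over $\Sigma V(X)$ is some finite number $D$.
Finally, homotope $\Sigma V\to\id$ to have dilation at most $\varepsilon/D$.
\end{proof}

\begin{prop}\label{core}
The map $N\to\id$ is thin through dimension $4k-C$.
\end{prop}

\begin{proof}
Model $\Lambda$ by a natural complex with finitely many cells in each dimension, and none of dimension at most $\mu-c$ except the base point. Let $\Lambda^L$ be its $L$-skeleton, where $L=2k-C$ for a suitably large $C$.
By \eqref{loops}, $\tilde C_*\Lambda$ has slack $-c$ through degree $L$. For a large $\ell_0$, realize $\Phi_{\ell_0}$ by a map $\Psi:\Lambda^L\to\Lambda^L$ that is homotopic to the inclusion in $\Lambda$, as in the proof of
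Proposition \ref{iterate}. Let $\Lambda'$ be the reduced mapping torus of $\Psi$. The inclusion of $\Lambda^L$ extends to a map $\Lambda'\to\Lambda$.

The chain complex of $\Lambda'$ is the cone of $1-\Phi_{\ell_0}$. The map $\Phi_{\ell_0}$ acts on this cone and is homotopic to the identity there. Taking its powers, as in Lemma \ref{ext}, we see that
$\tilde C_*\Lambda'$ has slack $-c-\frac13$ in all degrees, if $\ell_0$ is large.

Put $V=E\wedge\Lambda'$. The map $\Sigma V\to\Sigma M\to\id$ lifts to $Z_I$, because $g$ stably factors through $I$. We choose $L$ so that $\dim\Sigma V$ lies in the range of \eqref{stage}.
Then Lemma \ref{passive} applies to $V$.

Let $\Pi$ be the double mapping cylinder of
$$\Lambda'\wedge\Lambda\longleftarrow\Lambda'\wedge\Lambda'\longrightarrow\Lambda\wedge\Lambda',$$
with the involution that exchanges the factors and the two ends. Put $N'=(E\wedge S^{c\,\sgn}\wedge\Pi)_{hC_2}$. It maps to $N$. If we use $\Lambda^L$ in place of $\Lambda'$, then the map from the cylinder to
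$\Lambda\wedge\Lambda$ has cofiber $(\Lambda/\Lambda^L)^{\wedge2}$, which is $(2L+1)$-connected. So every map to $N$ from a natural complex of dimension at most $2L$ factors through $N'$. It is enough to show that
$N'\to\id$ is thin through dimension $4k-C$.

Let $N'_0\subset N'$ be the part coming from the two ends. The involution exchanges them, so $N'_0\simeq E\wedge S^c\wedge\Lambda'\wedge\Lambda$. On $N_0'$, the map $g$ acts through the diagonal copy of $\R^q$
in $\R^q\oplus\R^q$. Without the group action, we can rotate this copy to the first summand. So $N'_0\to\id$ is equivalent to the Whitehead product $V*M\to\id$, which is thin by Lemma \ref{passive}. The quotient is
$$N'/N'_0=\big(E\wedge S^{(c+1)\sgn}\wedge\Lambda'\wedge\Lambda'\big)_{hC_2}.$$
Its chain complex is an extension of complexes $(\tilde C_*\Lambda')^{\otimes2}[e]$ with $e\ge2c+1$. So it has slack
$2c+1-2(c+\frac13)=\frac13$, and Proposition \ref{iterate} finishes the proof.
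\end{proof}

\subsection{Proof of (c)}
Let $G$ be the fiber of $N\to\id$. It is admissible, and $P_1G=\Omega Q$. Its first three derivatives have finite type, since $\partial_tN=\partial_t\Sigma^\infty N$ for $t\le3$. The class $\alpha$ gives a natural map
$\Sigma^{d-1}K\to P_1G(K)$. We try to lift it up the tower \eqref{tower}.

The first obstruction lies in
$$\pi_{d-1}\big(\Sigma D_2G(S^0)\big)=\pi_d\big((\Sp/\mathcal E)\wedge\mathbb{RP}^\infty_+\big)=H_d(\mathbb{RP}^\infty;\Z),$$
and it is additive in $\alpha$. This group is zero for even $d$, and $\Z/2$ for odd $d$. By naturality under $\Omega\,\id\to G$, the obstruction is the Hurewicz image of a class in $\pi_d^S(\mathbb{RP}^\infty_+)$.
If it is non-zero, then the top cell of $\mathbb{RP}^d$ splits off stably, and so $d=1$, $3$ or $7$ by Adams's theorem \cite{A}. In these stems the $2$-primary part is cyclic, with a generator of filtration $1$.
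So $\alpha$ is divisible by $2$ there. In all cases the obstruction vanishes, and we get a lift to $P_2G$.

The second obstruction lies in $\pi_{d-1}(\Sigma\partial_3G)_{h\Sigma_3}$. By the transfer, some odd multiple of it comes from $\pi_{d-1}(\Sigma\partial_3G)_{h\Sigma_2}$. We precompose our lift with a map of that odd degree on $S^{d-1}$,
which replaces $\alpha$ by an odd multiple $\alpha'$. By the Yoneda lemma, we now have a natural stable map
$$\Sigma^{d-1}K\to(\Sigma\partial_3G\wedge K^{\wedge2})_{h\Sigma_2}.$$
Smash it with $K$ and project to the $\Sigma_3$-orbits. This gives a natural stable map $\Sigma^{d-1}K\wedge K\to\Sigma D_3G(K)$. Its composite with the diagonal of $K$ is the obstruction, because the two agree for $K=S^0$.
Therefore the fiber $A_3$ of the diagonal map
$$\Sigma^{d-1}K\to Q(\Sigma^{d-1}K\wedge K)$$
maps to $P_3G$. Put $A=G\times_{P_3G}A_3$.

The functor $A$ is admissible, and its first three derivatives are those of $A_3$. They are extensions of $\partial_t(\id)\wedge S^{t(d-1)}$ by, for $t=2$, two copies of $\Sp^{d-2}$. Since $d\ge2$, they are $0$-connective.
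By Lemmas \ref{adm} and \ref{crit}, $\tilde C_*\Sigma A$ has slack $1$ through degree $4k-C$.

Let $Z$ be the mapping cone of $A\to G\to N$. The composite $G\to N\to\id$ has a canonical null-homotopy, so $N\to\id$ extends to $Z$. Since $Z/N=\Sigma A$, Propositions \ref{core} and \ref{iterate} show that
$Z\to\id$ is thin through dimension $4k-C$.

Finally, take $K=S^n$ with $n=m-d$ large. The map $\partial_1A\to\partial_1G$ is $\alpha':\Sp^{d-1}\to\Sp^{-1}$, and $N(S^n)$ is $m$-connected. By Lemma \ref{adm}(3), there is a class in $\pi_{m-1}A(S^n)$ whose image in
$\pi_{m-1}G(S^n)=\pi_m(S^n)$ is $\pm\alpha'$. The cone on it gives a class in $\pi_m(Z,N)=\pi_mZ(S^n)$ that maps to $\pm\alpha'$. By Lemma \ref{smooth}, $\alpha'$ is $k$-thin when $m\le4k-C$. Since $\alpha$ is a multiple of $\alpha'$,
it is $k$-thin as well. This completes the proof of the Main Theorem. \qed

\section{Open problems}

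The main problem left open is whether $k(\alpha,m)=m/p^s+O(1)$ for every class. The first undecided case is $\eta^3\in\pi_3^S$, whose threshold lies between $m/8-O(1)$ and $m/4+O(1)$.
The proof of Proposition \ref{core} does not iterate in an obvious way. It uses that a tuple of simplices in $\Lambda^L$ has at most one entry of dimension $k$ or more. For larger $L$ this fails, and our
estimate no longer gives positive slack on $N'/N_0'$. We do not know whether this reflects a real obstruction.

It would also be good to find the exact thresholds in the cases that we have determined up to a constant, and to treat unstable classes. Our constructions need $k$ to be large in terms of $\alpha$. In particular, they do not
decide whether every torsion class in $\pi_m(S^3)$ is $3$-thin.

\end{document}
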